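\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{pf}{\noindent{\sc Proof. }}{\hfill$\Box$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\sc Proof of #1. }}{\hfill$\Box$\par\medskip}
\newcommand{\dof}{\bf\boldmath}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}

\title{Integrals, Obstacles, and Cellular Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $r$-neighbor bootstrap percolation on $\{1,\ldots,L\}^d$ has a sharp metastability threshold in the presence of a small fixed density $q$ of permanent random obstacles, for all $2\le r<d$. The critical density of seeds is asymptotic to $(\lambda/\log_{(r-1)}L)^{d-r+1}$, with
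$$\lambda=\int_0^\infty-\log f(z^{d-r+1})\,dz,$$
where $f$ is a two-parameter deformation of a function of Holroyd, Liggett and Romik. The parameters are determined by the random medium, and we compute them to first order in $q$. At $q=0$ the argument gives a self-contained proof of the theorem of Balogh, Bollob\'as, Duminil-Copin and Morris for $r<d$.
\end{abstract}

\section{Introduction}

Fix integers $2\le r<d$, and write $h=d-r+1\ge2$. Given $\alpha_1\ge0$ and $\alpha_2>0$, let $f(z)$ be the larger root of
\begin{equation}\label{deff}
f^2=(1-uv)f+uv(1-v),\qquad u=e^{-\alpha_1z},\quad v=e^{-\alpha_2z},
\end{equation}
and define
$$\Lambda(\alpha_1,\alpha_2)=\int_0^\infty-\log f(z^h)\,dz.$$
For $(\alpha_1,\alpha_2)=(0,1)$ we have $f(z)=f_{2,3}(e^{-z})$ in the notation of Holroyd, Liggett and Romik \cite{hlr}, and the integral with $h$ replaced by $1$ equals $\pi^2/18$. We will show that the numbers $\Lambda$ are the metastability thresholds of bootstrap percolation in a random medium.

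Let each site of $\Z^d$ be an {\dof obstacle} with probability $q$ and a {\dof seed} with probability $p$, all choices being independent. The model evolves as follows.
\begin{enumerate}
\item[(i)] Initially, the active sites are the seeds in $\{1,\ldots,L\}^d$ that are not obstacles.
\item[(ii)] A site with at least $r$ active nearest neighbors becomes active, unless it is an obstacle. Active sites stay active.
\end{enumerate}
Let $I(L,p,q)$ be the probability that a path of eventually active sites joins two opposite faces of the cube. Write $\log_{(k)}$ for the $k$-fold iterated logarithm.

\begin{thm}\label{main}
There is $q_0=q_0(d)>0$ such that for each fixed $q\in[0,q_0]$ there is a constant $\lambda=\lambda(d,r,q)\in(0,\infty)$ with the following property. As $L\to\infty$ and $p\to0$,
\begin{enumerate}
\item[(i)] if $\liminf p^{1/h}\log_{(r-1)}L>\lambda$ then $I(L,p,q)\to1$;
\item[(ii)] if $\limsup p^{1/h}\log_{(r-1)}L<\lambda$ then $I(L,p,q)\to0$.
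\end{enumerate}
Its value is $\lambda=\Lambda(\alpha_1(q),\alpha_2(q))$, with $\alpha_1(q),\alpha_2(q)$ as in (\ref{alpha}) below.
\end{thm}

In case (i) we prove more. With probability tending to $1$, every site of the cube becomes active apart from those in a set $P$ that depends only on the obstacles. This set has finite components and density $O(q)$.

\paragraph{The constant.}
A growing droplet advances through $h$-dimensional layers, and each layer has to be ignited by a seed. Whether a particular seed succeeds depends on the obstacles around it. The numbers $\alpha_1(q)$ and $\alpha_2(q)$ are the densities of the sites at which a seed ignites exactly one layer and two consecutive layers respectively.

\begin{thm}\label{small}
As $q\to0$,
$$\alpha_1(q)=r-2-(r^2-2r-2)q+O(q^2),\qquad \alpha_2(q)=1-(r+1)q+O(q^2),$$
and
$$(1-q)^{-1/h}\,\lambda(d,r,0)\le\lambda(d,r,q)\le(1+O(q))\,\lambda(d,r,0).$$
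\end{thm}

Thus obstacles alter the ratio $\alpha_1/\alpha_2$, and with it the shape of the integrand. Since $I$ is monotone in $q$, it also follows that the threshold is exactly $\lambda(d,r,0)$ whenever $q\to0$ along with $p$, however slowly.

\paragraph{Remarks.}
Without obstacles, the order of the threshold was found in \cite{al,cc,cm}. The sharp constant was found by Holroyd \cite{hol} for $d=r=2$, in \cite{bbm} for $d=r=3$, and by Balogh, Bollob\'as, Duminil-Copin and Morris \cite{bbdm} in general. Their constant is $\Lambda(r-2,1)$. Sharp thresholds for other neighborhoods appear in \cite{hlr,dh}. All these results concern a homogeneous lattice. We are not aware of an earlier sharp metastability threshold in the presence of obstacles.

The model with obstacles is known as polluted bootstrap percolation, and is due to Gravner and McDonald \cite{gm}. The restriction $r<d$ is essential: for $r=d$ and fixed $q>0$, the final density tends to $0$ with $p$ (see \cite{gm,gh,ghs}). For $r<d$, the statement that sparse obstacles do not stop growth on $\Z^d$ is Conjecture 4.6 of Morris \cite{mor}. Gravner and Holroyd \cite{gh} proved the case $r=2$ using random surfaces. We need a quantitative form of that statement as a tool, and we derive it directly. We do not know how large $q$ may be taken.

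Several of our ingredients are borrowed. The sorting of obstacles into islands is a standard device (see \cite{drs}), and Lemma \ref{erode} is a stability statement of Toom's type \cite{toom}. The growth mechanism for $q=0$ is from \cite{bbm}. The merging of clusters is from \cite{al}. The recursion in Proposition \ref{base} is Holroyd's hierarchy method \cite{hol}, run with short steps as in \cite{ghm}. Induction on dimension goes back to \cite{cc,cm}, and covering by tilted polytopes is related to the icebergs of \cite{bdms,bbms}.

Two difficulties are particular to obstacles. First, they leave holes in the droplet, which must be kept from growing as layers are added. Second, the chance that a seed ignites a layer depends on the shape of the active region behind it. The usual comparison with slabs whose exterior is active changes that shape. We use instead barriers that look, at every step, exactly like the region behind a growing layer.

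The only outside results used are the Harris and van den Berg--Kesten (BK) inequalities and planar duality (see \cite{grim}), Hoeffding's inequality, and the ergodic theorem.

\section{Integrals}

This section collects the facts we need about $f$. The first is a variant of the $k$-gap lemma of \cite{hlr}.

\begin{lemma}\label{cover}
Let $U_1,U_2,\ldots$ and $V_1,V_2,\ldots$ be independent events with probabilities $1-u$ and $1-v$ respectively. Let $a_n$ be the probability that $U_i\cup V_i\cup V_{i+1}$ occurs for all $1\le i\le n$. Then $f^{n+1}\le a_n\le f^n$, where $f$ is the larger root of the quadratic in (\ref{deff}).
\end{lemma}

\begin{pf}
Conditioning on $U_1\cup V_1$ gives $a_n=(1-uv)a_{n-1}+uv(1-v)a_{n-2}$, with $a_0=a_{-1}=1$. Since $f\le1$, the bounds follow by induction.
\end{pf}

In particular $f$ is non-increasing in $u$ and in $v$. It is also continuous in $(u,v)\in[0,1]^2$. Put $g(z)=-\log f(z)$.

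\begin{lemma}
The function $g$ is positive, decreasing and convex on $(0,\infty)$, and $g(z)\le-\log(1-e^{-\alpha_2z})$. Hence $0<\Lambda<\infty$.
\end{lemma}

\begin{pf}
With $y=f/(uv)$, equation (\ref{deff}) reads $(1-f)(1+y)=v$. So $1-v\le f<1$, and then (\ref{deff}) gives $y^2\ge f^2\ge1-v$. Put $\gamma=\log f$, $\xi=\log y=\gamma+(\alpha_1+\alpha_2)z$ and $w=\alpha_2z$. Then $\gamma=\Phi(\xi,w)$, where
$$\Phi(\xi,w)=\log(1+e^\xi-e^{-w})-\log(1+e^\xi).$$
Writing $S=1+y-v$, we have $0<\Phi_\xi<1$, $\Phi_w>0$, and
$$\Phi_{\xi\xi}=-\frac{yv(y^2-1+v)}{S^2(1+y)^2},\qquad \Phi_{\xi w}=-\frac{yv}{S^2},\qquad \Phi_{ww}=-\frac{v(1+y)}{S^2}.$$
None of these three is positive. Differentiating once gives $\gamma'>0$, so $\xi'>0$. Differentiating again gives
$(1-\Phi_\xi)\gamma''=\Phi_{\xi\xi}\xi'^2+2\Phi_{\xi w}\xi'w'+\Phi_{ww}w'^2\le0$.
\end{pf}

For $\eta>0$, let $\tilde g\le g$ be obtained by replacing $g$ on $[0,\eta]$ with its tangent line at $\eta$. For $x\in[0,\infty)^{h+1}$ write $\hat x_i=\prod_{k\ne i}x_k$, and let
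$$W(x)=\inf\int\sum_{i=1}^{h+1}\tilde g(\hat y_i)\,dy_i,$$
where the infimum is over increasing piecewise linear paths $y$ from $0$ to $x$.

\begin{lemma}\label{var}
\begin{enumerate}
\item[(i)] If $x\le y$ then $W(y)\le W(x)+\sum_i(y_i-x_i)\tilde g(\hat x_i)$.
\item[(ii)] If $x\vee y\le w\le x+y$ then $W(w)\le W(x)+W(y)$.
\item[(iii)] Given $\eps>0$, one can choose $\eta$ and $b$ so that $W(x)\ge(h+1)(\Lambda-\eps)$ whenever $\sum_ix_i\ge b$.
\end{enumerate}
\end{lemma}

\begin{pf}
Part (i) holds because $\tilde g$ is decreasing. For (ii), follow a path to $x$ and continue along $(x+y(t))\wedge w$, where $y(t)$ is a path to $y$. This continuation lies above $y(t)$ and has no larger increments.

For (iii), write $\tilde g(z)=\int_0^\infty(c-z)_+\,\tilde g''(c)\,dc$. Suppose that $(h+1)c^{1/h}\le b$, and stop a path to $x$ at the point $y^*$ whose coordinates sum to $(h+1)c^{1/h}$. By the inequality of arithmetic and geometric means,
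$$\int\sum_i(c-\hat y_i)_+\,dy_i\ \ge\ c\sum_iy^*_i-\prod_iy^*_i\ \ge\ hc^{(h+1)/h}=(h+1)\int_0^\infty(c-z^h)_+\,dz.$$
Integrate against $\tilde g''(c)\,dc$, and let $b\to\infty$ and then $\eta\to0$.
\end{pf}

\section{Obstacles}

Here we describe the geometry of the obstacles, define $\alpha_1(q)$ and $\alpha_2(q)$, and deduce Theorem \ref{small} from Theorem \ref{main}. Let $Q$ be the set of obstacles and $A$ the set of seeds. Distances are in the supremum norm, and $B(X,t)$ is the set of sites within distance $t$ of $X$. The {\dof closure} of a set is the final active set when its non-obstacle sites are initially active.

\paragraph{Hulls.}
Put $E=8d+8$. Let $M$ be a large even integer depending only on $d$, and set $L_0=1$ and $L_{k+1}=M(k+1)^2L_k$. Define $Q_0=Q$ and
$$Q_{k+1}=\{a\in Q_k:\ 4L_k<|a-a'|\le L_{k+1}\text{ for some }a'\in Q_k\}.$$
Thus two sites of $Q_k\setminus Q_{k+1}$ that are within distance $L_{k+1}$ are within distance $4L_k$. The {\dof hulls} are the sets
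$$P_k(C)=\bigcup_{i<k}B(Q_i,CL_i),\qquad P(C)=\bigcup_{i\ge0}B(Q_i,CL_i).$$
We only use $C\le10^4E$, and $M$ is taken large enough for all such $C$.

The event $\{x\in Q_k\}$ depends only on $Q\cap B(x,2L_k)$. So its probability $q_k$ satisfies $q_{k+1}\le(3L_{k+1})^dq_k^2$. Since $\sum_k2^{-k}\log L_k<\infty$, there is $c=c(d)$ such that for $q\le q_0:=1/(4c)$ and $n\ge1$,
\begin{equation}\label{rare}
\prob\Big(B(0,n)\text{ meets }\bigcup_{i\ge k}B(Q_i,CL_i)\Big)\le n^d(cq)^{2^k}.
\end{equation}
We assume $q\le q_0$ from now on. The next three lemmas hold for every set $Q$.

\begin{lemma}\label{path}
Let $C\ge26$. Consider a sequence of sites of $P(C)$, with steps of length at most $10$, that avoids $B(Q_i,CL_i)$ for all $i>k$. Its diameter is at most $3CL_k$.
\end{lemma}

\begin{pf}
By induction, any stretch that also avoids $B(Q_k,CL_k)$ has diameter at most $L_k$, and is empty if $k=0$. So we may assume that each term lies within $(C+11)L_k$ of some site of $Q_k$. These sites are not in $Q_{k+1}$. Proceeding along the sequence, we see that they all lie within $4L_k$ of the first. So the diameter is at most $(2C+26)L_k$.
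\end{pf}

\begin{lemma}\label{dens}
Let $C\ge5$ and $z\notin P(41C)$. Of any $n$ consecutive sites on an axis-parallel line in $B(z,2n)$, at most half lie in $P(C)$.
\end{lemma}

\begin{pf}
Let $k$ be least with $L_k\ge n/(20C)$. The sites avoid $B(Q_i,CL_i)$ for $i\ge k$. So those in $P(C)$ lie in $B(Q_i\setminus Q_{i+1},CL_i)$ for some $i<k$. This set contains at most $3CL_i$ of any $L_{i+1}/2$ consecutive sites. The total is at most
$\sum_{i<k}3CL_i(2n/L_{i+1}+1)\le12Cn/M+3n/10\le n/2$.
\end{pf}

\begin{lemma}\label{erode}
Let $F$ be a finite set of sites. Suppose that for each $x\in F\setminus P(C)$, at least two of $x+e_1,\ldots,x+e_d$ lie in $F$. Then $F\subseteq P(C+7)$. By symmetry, the same holds if some of the $e_i$ are replaced by $-e_i$.
\end{lemma}

\begin{pf}
Put $C'=C+7$ and $n_0=8d(C'+4)+1$. Let $\eps_0=0$ and $\eps_{k+1}=\eps_k+n_0L_k/L_{k+1}$, so that $\eps_k\le1/n_0$. A {\em $(k,i)$-jump} from $x$ is a move to a site $x'\in F\setminus P_k(C')$ such that $x'-x$ has non-negative coordinates, their sum (the {\em length}) lies in $[L_k/4,L_k]$, and $x'_i-x_i\le\eps_kL_k$.

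We claim that for every $i$ there is a $(k,i)$-jump from each $x\in F\setminus P_k(C')$ whose distance from $Q_j$ exceeds $CL_j+2L_k$ for all $j\ge k$. A site of $F\setminus P(C')$ would satisfy this for all $k$, making $F$ infinite. So the claim implies the lemma.

The case $k=0$ is the hypothesis. Let $x$ satisfy the conditions for $k+1$. The sites of $Q_k$ within $L_{k+1}/2$ of $x$, if any, all lie within $4L_k$ of one of them, say $a$. Make $(k,i)$-jumps from $x$ until the total length is at least $L_{k+1}/4$, with one possible detour.

The detour begins the first time we are within $(C'+4)L_k$ of $a$. At that time some coordinate, say the $i'$th, differs from that of $a$ by more than $C'L_k$. The detour consists of $n_0$ jumps of type $(k,i')$. They change that coordinate by at most $L_k$, so we stay farther than $(C+6)L_k$ from $a$. Afterwards our coordinate sum exceeds that of $a$ by more than $d(C'+4)L_k$, so we never again come within $(C'+4)L_k$ of $a$.

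The total length is at most $L_{k+1}/3$, so the inductive hypothesis applies to every jump. The endpoint is outside $P_{k+1}(C')$, and the $i$th coordinate has grown by at most $\eps_kL_{k+1}+n_0L_k$. We have made a $(k+1,i)$-jump.
\end{pf}

Put $P=P(5E)$. A {\dof lump} is a component of $P$, where sites at distance at most $10$ count as adjacent. By (\ref{rare}) and Lemma \ref{path}, all lumps are almost surely finite. For the same reason, the probability that $\{1,\ldots,L\}^d$ meets a lump of diameter at least $L/2$ tends to $0$.

\paragraph{Ignition.}
For $j<d$, let $\HH_j$ be the set of sites $x$ such that $x_{j+1},\ldots,x_d$ are not all zero and the last non-zero one is negative. Its {\dof edge} is $V_j=\Z^j\times\{0\}^{d-j}$. A {\dof half-space of level $j$} is an image of $\HH_j$ under a symmetry of the lattice. The half-spaces of level $d$ are $\HH_d=\emptyset$ and $\Z^d$, and $V_d=\Z^d$. A site outside a half-space of level $j$ has at most $d-j$ neighbors in it, with equality exactly on the edge. Note that $d-h=r-1$.

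Let $\HH$ have level $h$, and let $a\notin\HH$ lie in or adjacent to its edge. At most one lump $\Gamma$ is within distance $3$ of $a$. If there is none, we say that $a$ {\dof ignites} $\HH$. Otherwise let $\Xi$ be the closure of $(\HH\setminus\Gamma)\cup\{a\}$ when only the obstacles in $\Gamma$ are kept. We then say that $a$ {\dof ignites} $\HH$ if
$$\Xi\not\subseteq\HH\cup B(\Gamma,3).$$
This is a property of $Q$ alone.

Let $G^n$ be the set of sites that ignite $\HH_h+ne_{h+1}$. Such sites have $x_{h+1}\in\{n,n+1\}$. The {\dof double} sites of layer $n$ are those in $G^{n-1}\cap G^n$. Its {\dof single} sites are those in $G^n\setminus(G^{n-1}\cup G^{n+1})$. Define
\begin{equation}\label{alpha}
\begin{split}
\alpha_1(q)&=\mathbf{E}\,\#\{\text{single sites }x\text{ of layer }0:\ x_1=\cdots=x_h=0\},\\
\alpha_2(q)&=\prob(0\text{ is a double site of layer }0).
\end{split}
\end{equation}
By (\ref{rare}), $\alpha_2(q)>0$ (we decrease $q_0$ if necessary). From now on $f$, $g$ and $W$ have these parameters, $\lambda=\Lambda(\alpha_1(q),\alpha_2(q))$, and
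$$\ell=p^{-1/h}.$$

A {\dof core} in $U\subseteq\Z^d$ is a set $F\subseteq U$ such that each site of $F\setminus Q$ is not a seed and has at most $r-1$ neighbors in $U\setminus F$. A core restricts to a core in any subset of $U$. The never-active sites of $\{1,\ldots,L\}^d$ form a core in that cube.

\begin{lemma}\label{ignite}
Let $\HH$ have level $h$ and edge $V$. Let $a$ be a seed that ignites $\HH$, and suppose that no lump of diameter more than $K-20$ is within distance $3$ of $a$. If $F$ is a core in $B(a,K-1)$ with $F\cap\HH\subseteq P$, then some site of $V\cap B(a,K-1)$ lies in neither $F$ nor $P$.
\end{lemma}

\begin{pf}
Take $\HH=\HH_h$. If no lump is within distance $3$ of $a$, the site of $V$ nearest to $a$ will do. Otherwise let $y$ be the first site outside $\HH\cup B(\Gamma,3)$ to be activated in the construction of $\Xi$. It is at distance $4$ from $\Gamma$. Within distance $10$ of $\Gamma$ we have $P=\Gamma$. So by induction neither $y$ nor any site activated before it lies in $F$.

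Even without obstacles, the closure of $\HH\cup\{a\}$ is contained in $\HH\cup V\cup(V+e_{h+1})\cup\{a\}$. If $y\in V$ we are done. Otherwise $y-e_{h+1}$ lies in $V\setminus P$. It has $r$ neighbors outside $F$, namely $y$ and its $r-1$ neighbors in $\HH$, so it is not in $F$.
\end{pf}

\begin{pfof}{Theorem \ref{small}}
By (\ref{rare}), outside an event of probability $O(q^2)$ the ball $B(0,20E)$ contains at most one obstacle $o$ and misses $B(Q_i,5EL_i)$ for $i\ge1$. The only lump that can then be relevant is $\Gamma=B(o,5E)$. The closure of $\HH_h\setminus\Gamma$ is $\HH_h\setminus\{o\}$: in lexicographic order, each site has at least $d-1\ge r$ active predecessors.

Since $h\ge2$, removing one site does not disconnect $V_h$. So $0$ ignites $\HH_h$ unless $o=0$. For $i>h$, the site $e_i$ ignites $\HH_h$ unless $o$ is $e_i$, $0$, or one of the $r-1$ neighbors of $0$ in $\HH_h$. Up to $O(q^2)$ this gives
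$$\alpha_2=1-(r+1)q,\qquad \alpha_1+2\alpha_2=1-q+(r-1)\big(1-(r+1)q\big),$$
and the expansions follow.

The function $\Lambda$ is non-increasing in each variable and homogeneous of degree $-1/h$, which gives the upper bound on $\lambda$. The lower bound follows from Theorem \ref{main}, since $I(L,p,q)\le I(L,(1-q)p,0)$.
\end{pfof}

\section{Growth}

The goal of this section is Theorem \ref{main} (i).

\paragraph{Forts.}
A {\dof $j$-box} of {\dof size} $n$ is a product of $d$ integer intervals. Of these, $d-j$ are single points. The other $j$ have $n+1$ or $n+2$ sites, the shortest having $n+1$. If all $j$ have $n+1$ sites it is a {\dof cube}. Any cube in a $j$-box $Z$ can be enlarged to $Z$ through a {\dof chain} of $j$-boxes. Each step adds one {\dof facet}, which is a $(j-1)$-box, and there are at most $j$ facets of each size.

For $h-1\le j\le d$ put $C_j=8(d-j)+1$. A {\dof fort} in a $j$-box $Z$ is a set $F\subseteq Z$ such that each site of $F\setminus P(C_j)$ is not a seed and has at most $j-h$ neighbors in $Z\setminus F$. A set $F$ is {\dof clean} on $Z$ if $F\cap Z\subseteq P(C_j+7)$. Note that $C_j+7=C_{j-1}-1\le E$. The box $Z$ is {\dof swept} if every fort in it is clean. All $(h-1)$-boxes are swept.

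\begin{lemma}\label{step}
Let $Z\subset Z'$ be consecutive $j$-boxes of a chain, with $Z\not\subseteq P$, and let $S=Z'\setminus Z$. Let $F$ be a fort in $Z'$ that is clean on $Z$. Then $F\cap S$ is a fort in $S$. If $F$ is clean on $S$, then it is clean on $Z'$.
\end{lemma}

\begin{pf}
Each site of $S\setminus P(C_{j-1})$ has a neighbor in $Z\setminus P(C_j+7)$, and that neighbor is not in $F$. This proves the first assertion.

If $F$ is clean on $S$ then $F\subseteq P(E)$. Let $n$ be the size of $Z'$, and let $k$ be least with $n+1\le4EL_k$. Since $Z'$ has a site outside $P(5E)$, it avoids $B(Q_i,EL_i)$ for $i\ge k$. If $k=0$ then $F$ is empty. Otherwise, by Lemma \ref{path}, each component of $F$ has diameter at most $3EL_{k-1}<n$.

Fix a component. In each of the $j$ directions it misses one of the two faces of $Z'$, and we orient the coordinates towards these faces. Each of its sites then has $j$ forward neighbors in $Z'$. For a site outside $P(C_j)$, at least $h\ge2$ of them are in the component. Now apply Lemma \ref{erode}.
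\end{pf}

The point of the lemma is that the constant returns to $C_j+7$ after every step. Taking $j=h$, we obtain the following.
\begin{equation}\label{spark}
\text{A fort in an $h$-box that omits some site outside $P$ is clean.}
\end{equation}
Now let $Z$ be an $(h+1)$-box containing a site outside $P(205E)$. By Lemma \ref{dens} and (\ref{spark}), each facet $S$ of size $n$ in a chain starting at that site satisfies
\begin{equation}\label{crude}
\prob(S\text{ is swept}\mid Q)\ge1-e^{-p(n+1)^h/2}.
\end{equation}
Multiplying these bounds by the Harris inequality, and including a factor $p$ for the first site, gives
\begin{equation}\label{crude2}
\prob(Z\text{ is swept}\mid Q)\ge e^{-O(\ell)},
\end{equation}
whatever the size of $Z$. Call a site {\dof good} if it is outside $P(10^4E)$. This has probability at least $3/4$.

Sweeping makes no use of seeds outside the box, so it cannot give the sharp constant. We need a second notion. Let $K$ be a large constant, and let $Z$ be a $j$-box in the edge of a half-space $\HH$ of level $j$. Let $U(Z)$ be $Z$ thickened by $K$ in each of the $d-j$ directions normal to the edge. Say that $Z$ is {\dof filled} if every core $F$ in $U(Z)$ with $F\cap\HH\subseteq P(C_j-1)$ is clean on $Z$. (For $j=d$ we take $\HH=\emptyset$.) For such $F$ the set $F\cap Z$ is a fort, so swept boxes are filled. Both properties are increasing in $A$.

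Suppose that such an $F$ is clean on a box $Z'\subset Z$ of size at least $K$. Let $S$ be the next facet in a chain, at distance at least $K$ from the parallel faces of $Z$. Adding to $\HH$ the part of its edge behind $S$ gives a half-space $\HH'$ of level $j-1$. We have $U(S)\subseteq U(Z)$ and $\HH'\cap U(S)\subseteq\HH\cup Z'$. So if $S$ is filled relative to $\HH'$, then $F$ is clean on $S$, and Lemma \ref{step} applies.

\paragraph{Nucleation.}
A function of $n$ is {\dof negligible} if it does not depend on $p$ and is $o(n^{-C})$ for every $C$.

\begin{lemma}\label{amplify}
Fix $j\ge h$ and $\delta>0$. Let $Z$ be a $j$-box of size $n$, and let $t=\lceil n^{\delta/4j}\rceil$. Suppose that
\begin{enumerate}
\item[(a)] $(j-1)$-boxes of size $n'\ge t$ fail to be swept with probability negligible in $n'$;
\item[(b)] each cube of size $t$ in $Z$ has probability at least $n^{\delta-j}$ of being swept and having a good lowest corner.
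\end{enumerate}
Then $Z$ fails to be swept with probability negligible in $n$. The same holds with ``filled'' in (b) and in the conclusion.
\end{lemma}

\begin{pf}
Place order $(n/t^2)^j$ cubes in $Z$ at spacing $t^2$. Let $k$ be least with $L_k\ge t+K$. Modify the event in (b) by replacing every hull $P(C)$ with $P_k(C)$. The modified event contains the original one, because near a good corner the hulls agree. The modified events are independent for large $n$, since $L_k=t^{1+o(1)}$. So one of them occurs, except with probability $\exp(-\Omega(n^{\delta/2}))$.

We have $\log L_k=O(k\log k)$, so $2^k/\log n\to\infty$. By (\ref{rare}), outside an event of negligible probability the modified and original events all coincide. Outside another such event, every $(j-1)$-box in $Z$ of size at least $t$ is swept. Now apply Lemma \ref{step} along a chain from the successful cube to $Z$.
\end{pf}

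Fix $\eps>0$. Define $\hat N_h=\ell^2$ and $\hat N_j=\exp(\hat N_{j-1}^{d+1})$ for $j>h$. Define also
$$N_{h+1}=e^{(\lambda+\eps)\ell},\qquad N_{h+2}=\exp(N_{h+1}^{1+\eps}),\qquad N_j=\exp(N_{j-1}^{d+1})\quad(j\ge h+3).$$
As $p\to0$, both $\hat N_{j-1}$ and $N_{j-1}$ are $N_j^{o(1)}$.

\begin{prop}\label{grow}
If $K$ is large and $p$ is small, the following hold outside events of probability negligible in $n$.
\begin{enumerate}
\item[(i)] A given $j$-box of size $n\ge\hat N_j$ is swept, for $h\le j\le d$.
\item[(ii)] A given $j$-box of size $n\ge N_j$ is filled, for $h+1\le j\le d$.
\end{enumerate}
\end{prop}

\begin{pf}
We prove (i) and then (ii), each by induction on $j$, using Lemma \ref{amplify}. Its hypothesis (a) is supplied by (i), or is trivial when $j=h$. To check (b), we grow a chain from the corner $z$ of the cube and apply the Harris inequality given $Q$. Note that if an event $\mathcal E$ has probability $1-o(1)$, then with probability at least $1/2$ the site $z$ is good and $\prob(\mathcal E\mid Q)\ge1/2$.

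{\em Part (i).} For $j=h$ it suffices that $z$ is a good seed. This has probability at least $3p/4\ge n^{1/2-h}$. For $j>h$, let $\mathcal E$ be the event that all facets of the chain of size at least $\hat N_{j-1}$ are swept. Require also that the cube of size $\lceil\hat N_{j-1}\rceil$ in the chain consists of seeds. The probability is at least $\frac14p^{(\hat N_{j-1}+2)^d}\ge1/n$.

{\em Part (ii), $j\ge h+2$.} Let $\mathcal E$ be the event that the facets of size at least $N_{j-1}$ are filled and those of size at least $t-K-1$ are swept. For $j\ge h+3$, start from a cube of seeds as in (i). For $j=h+2$, require instead that $z$ is a seed and that all smaller facets are swept. If $z$ is good, then each of these facets has a site outside $P(205E)$ by Lemma \ref{dens}. So by (\ref{crude2}) the probability is at least $\exp(-O(\ell N_{h+1}))\ge1/n$.

{\em Part (ii), $j=h+1$.} It suffices to obtain a probability of at least $\exp(-(h+1)(\lambda+\eps/2)\ell)$. Let $z$ be a good seed, and grow the cubes $z+[0,m]^{h+1}$. For each direction and each $m$ we must clean one facet. It contains an $h$-dimensional cube of $m^h$ sites. Choose $\eta$ small and $b$ large. By (\ref{crude}), the facets with $m\notin[\eta\ell,b\ell]$ are all swept with conditional probability at least $e^{-\eps\ell/10}$.

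In each direction, divide the remaining values of $m$ into blocks of a large constant length $s$. Consider a block starting at $m$. Call a site {\em usable} if
\begin{itemize}
\item its $h$ lateral coordinates lie in those of the first $h$-dimensional cube of the block, at distance more than $K$ from its boundary, and
\item no lump of diameter more than $K-20$ is within distance $3$ of it.
\end{itemize}
By Lemma \ref{ignite} and (\ref{spark}), a facet becomes clean if some usable seed ignites the half-space behind it.

Call the block {\em typical} if each of its layers, and the following layer, has at least $\alpha_1m^h-\eta'\ell^h$ usable single sites and $\alpha_2m^h-\eta'\ell^h$ usable double sites. Given $\eta'>0$ we choose $K$ large. By the ergodic theorem, each block is then typical with probability $1-o(1)$, uniformly in $m$. So with probability at least $1/2$, the site $z$ is good and all but a fraction $o(1)$ of the blocks are typical.

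By (\ref{crude}), the atypical blocks together cost a factor $e^{-o(\ell)}$. By Lemma \ref{cover} and the continuity of $f$, all layers of a typical block are ignited with conditional probability at least $\exp(-(s+1)(g(pm^h)+\eta''))$. Here $\eta''\to0$ as $\eta'\to0$ and $p\to0$. Summing over blocks and directions, the typical blocks cost at most
$$(h+1)(1+1/s)\big(\lambda+b\eta''+o(1)\big)\ell$$
in the exponent. Take $s$ large and $\eta'$ small.
\end{pf}

\begin{pfof}{Theorem \ref{main} (i)}
We have $\log_{(r-1)}N_d\le(1+\eps)(\lambda+\eps)\ell+O(1)$. So for $\eps$ small, eventually $L>N_d+1$. By Proposition \ref{grow}, with probability tending to $1$ every never-active site of the cube lies in $P$. Also with probability tending to $1$, the cube meets no lump of diameter $L/2$ or more. Planar duality in a two-dimensional section then gives a path outside $P$ between opposite faces.
\end{pfof}

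\section{Barriers}

It remains to prove Theorem \ref{main} (ii).

\paragraph{Groups.}
Let $k$ and $K$ be large constants. A {\dof pocket} is a component of $P_k(5E)$, in the sense used for lumps, of diameter at most $K$. Let $P^*$ be the union of the pockets. Throughout this section we remove all obstacles outside $P^*$, which can only enlarge closures. We also define ignition with pockets in place of lumps. The environment now has a finite range of dependence. Since lumps are finite, the resulting densities of single and double sites tend to $\alpha_1$ and $\alpha_2$ as $k,K\to\infty$.

A {\dof background} is a set $Y$ such that every site outside $Y$ has at most $r-1$ neighbors in $Y$. The sites with exactly $r-1$ are its {\dof corners}. Half-spaces of level at least $h+1$ have no corners. For a finite set $A'$ of seeds, let
$$X_Y(A')=A'\cup\big(\text{closure of }(Y\setminus P^*)\cup A'\big)\setminus Y,$$
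where $Y$ is removed only from the closure. Put $\kappa=2K+4$. A {\dof $Y$-group} is either a single seed, or a disjoint union of two $Y$-groups (its {\dof children}) whose sets $X_Y$ are within distance $\kappa$. We use three facts.

\begin{enumerate}
\item[(G1)] If $A'$ is a group then $X_Y(A')$ is connected by steps of length at most $\kappa$. Any finite $A'$ can be partitioned into groups whose sets $X_Y$ are at mutual distance more than $\kappa$ and have union $X_Y(A')$.
\item[(G2)] If no corner is within distance $1$ of the bounding box of $A'$, then $X_Y(A')$ lies in that box. So in the absence of corners, a group of $n$ seeds has diameter at most $\kappa(n-1)$. Also, a group of diameter at least $D\ge\kappa$ contains one with diameter in $[D,3D]$.
\item[(G3)] Let $Y\subseteq Y'$, and obtain $A''$ from $A'$ by deleting some seeds at distance more than $K+1$ from the complement of $Y'$. Then
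$X_Y(A')\subseteq X_{Y'}(A'')\cup(Y'\setminus Y)\cup(A'\setminus A'')$.
\end{enumerate}

To check these, note first that a newly activated site outside $Y$ has an earlier active neighbor outside $Y$. Next, adding the seeds $A'$ changes the closure inside $Y$ only in pockets that meet or adjoin $X_Y(A')$. Hence two sets of seeds whose sets $X_Y$ are more than $\kappa$ apart do not interact. Merging groups for as long as possible then gives (G1). The same observation shows that the deleted seeds in (G3) have no effect outside $Y'$. Fact (G2) holds because a site outside a box has at most one neighbor in it.

For $j\ge h+1$, define
$$w_j(D)=\sup\prob\big(x\text{ lies in an $\HH$-group with diameter in }[D,3D]\big).$$
The supremum is over sites $x$ and half-spaces $\HH$ of level at least $j$. For large $D$ the event depends only on $A$, $Q$ and $\HH$ within $B(x,4D)$. Every $\Z^d$-group is an $\emptyset$-group, so by symmetry we need only consider the half-spaces $\HH_i$, $i\ge j$.

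\paragraph{The critical scale.}

\begin{prop}\label{base}
Given $\eps>0$, one can choose $b$, $k$ and $K$ so that for small $p$,
$$w_{h+1}(b\ell)\le e^{-(h+1)(\lambda-\eps)\ell},\qquad\text{and, if }r\ge3,\qquad w_{h+2}(b\ell)\le e^{-2d\lambda\ell}.$$
\end{prop}

Take $\tilde g$ and $b$ from Lemma \ref{var} (iii). On $[0,(7b)^h]$ the function $\tilde g$ lies between two positive constants. Fix $x$, and discard all seeds outside the window $\Omega=B(x,3b\ell)$. Put $D_0=2d\kappa$, and call a set of $d+1$ seeds {\dof crowded} if its diameter is at most $3D_0$. The expected number of crowded sets is $O(\ell^dp^{d+1})=o(1)$.

A {\dof slab} in direction $i$ is the set of sites whose $i$th coordinate lies in a given interval of $s$ integers, where $s$ is a large constant. A group {\dof crosses} the slab if its range of $i$th coordinates contains this interval.

First let $\HH=\HH_j$, and suppose that $j\ge h+2$ or $i>j$. If $i>j$, consider only slabs at distance at least $2$ from $\{x_i=0\}$. Let $Y$ consist of $\HH$, the exterior of the slab, and the outer $K+2$ layers on each side of the slab. Then $Y$ has no corners. If the slab contains no crowded set, then by induction on merging, all $Y$-groups in it have diameter at most $D_0$. By (G1) and (G3), no $\HH$-group crosses it.

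Disjoint slabs are independent. So in these cases the probability of a group of extent at least $b\ell$ in direction $i$ is at most $e^{-C\ell}$ for every constant $C$. This proves the second bound of the proposition. For the first, we may now take $\HH=\HH_{h+1}$ and consider only the directions $i\le h+1$.

Let $H$ be a large constant, chosen before $s$. {\dof Row} $n$ is the set $V_{h+1}+ne_{h+2}$. If $r=2$ there is only row $0$, which is $\Z^d$. Consider the half-spaces of level $h$ of the form
\begin{equation}\label{rowhalf}
(\HH+ne_{h+2})\cup\{y\in\text{row }n:\ \pm y_i<m\},\qquad 0\le n\le H,\quad i\le h+1.
\end{equation}
Call $Q$ {\dof typical} if the following holds for each of these half-spaces near the window, and each box $S$ of lateral coordinates in the window. The numbers of single and double sites over $S$ are at most $\alpha_1|S|+\eta'\ell^h$ and $\alpha_2|S|+\eta'\ell^h$ respectively. Here $\eta'$ is a small constant, and $k,K$ are chosen large in terms of it. There are polynomially many conditions. By finite dependence and Hoeffding's inequality, $Q$ is atypical with probability at most $e^{-c\ell^h}$ for some $c>0$. This can be ignored because $h\ge2$. We fix a typical $Q$.

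A seed is {\dof low} if it is within distance $H+10D_0$ of $V_{h+1}$. A {\dof flaw} is a low seed or a crowded set. Given a slab in direction $i\le h+1$ and a box $S$ in the other $h$ of the first $h+1$ coordinates, the {\dof prism} is the part of the slab in $\Omega$ lying over $S$.

\begin{lemma}\label{block}
For suitable $\eta',H,s$ there is an event, determined by the seeds in the prism, on which we call the prism {\dof blocked}. It has the following properties for small $p$.
\begin{enumerate}
\item[(i)] If the prism is blocked, and the seeds of an $\HH$-group that lie in the slab but outside the prism include no flaw, then the group does not cross the slab.
\item[(ii)] The prism is unblocked with probability at most $\exp(-(1-4\eps)s\,\tilde g(p|S|))$. This probability tends to $0$ if $p|S|\to0$.
\end{enumerate}
\end{lemma}

\begin{pf}
Let the slab be $\{1\le y_1\le s\}$. Call $m$ a {\em left stop} for row $n$ if no seed of the prism ignites the half-space (\ref{rowhalf}) with the condition $y_1<m$. Define {\em right stops} using $y_1>m$. The prism is blocked if all the following hold.
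\begin{enumerate}
\item[(B1)] It contains no crowded set, and no two low seeds within distance $3D_0$.
\item[(B2)] There are $m_*\in[2D_0,\eps s]$ and $n_*\in[1,H]$ such that no seed of the prism is in or adjacent to $\{y\in\text{row }n_*:y_1=m_*\}$. There is a similar pair $m'_*,n'_*$ at the right end.
\item[(B3)] For one such choice, there are left stops $m_n$ for the rows $0\le n<n_*$ and right stops $m'_n$ for the rows $0\le n<n'_*$ such that
$$\eps s,\ m_{n_*-1},\ \ldots,\ m_0,\ m'_0,\ \ldots,\ m'_{n'_*-1},\ s-\eps s$$
is an increasing sequence with gaps at least $2D_0$.
\end{enumerate}
When $r=2$ we omit (B2) and put $n_*=n'_*=1$.

(i) Let $Y$ be the union of $\HH$, the set $\{y_1<m_*\}$ (omitted if $r=2$), the sets $\{y\in\text{row }n:y_1<m_n\}$ for $0\le n<n_*$, and their counterparts on the right. This is a background. Its corners on the left are the sets $\{y\in\text{row }n:y_1=m_n\}$ and the set in (B2), and similarly on the right. Within distance $D_0$ of the corner at $m_n$, the set $Y$ coincides with the half-space (\ref{rowhalf}).

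Consider the seeds of the given group that lie in the slab. We claim that each $Y$-group formed from them has a set $X_Y$ of diameter at most $D_0$.

Start with a single seed $a$. Then $X_Y(\{a\})=\{a\}$ unless $a\notin Y$ is in or adjacent to a corner. In that case $a$ is low, so it is in the prism, and it fails to ignite the corresponding half-space. With $\Gamma$ and $\Xi$ as in the definition of ignition, the set that agrees with $\Xi$ on $B(\Gamma,3)$ and with $Y$ elsewhere is closed under the dynamics. So $X_Y(\{a\})\subseteq B(\Gamma,3)$.

Now merge two groups that satisfy the claim. Their seeds form a set of diameter at most $3D_0$. By (B1) and the assumption on flaws, there are at most $2d$ of them, and they are farther than $4D_0$ from all corners. So (G2) gives the claim.

If the group crossed the slab, then by (G1) and (G3) some $Y$-group would have a set $X_Y$ of diameter at least $m'_0-m_0-2\kappa>D_0$. This proves (i).

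(ii) Condition (B1) fails with probability $o(1)$, since the prism has $O(1/p)$ low sites. For (B2) there are at least $\eps sH/20$ independent trials at each end. Each succeeds with probability bounded below in terms of $b$ and $d$. So for $H$ large, independently of $s$, (B2) fails with probability at most $2e^{-2\tilde g(0)s}$.

Suppose that (B2) holds and (B3) fails. Choose the stops greedily, working inwards from the two ends. We find at most $2H$ intervals in $[1,s]$, at mutual distance at least $3$, with total length at least $(1-2\eps)s-O(HD_0)$. On each of them, some fixed row has no stop of some fixed kind. The number of ways to specify these data is polynomial in $s$. Different intervals involve disjoint sets of seeds.

By Lemma \ref{cover}, typicality and the uniform continuity of $f$, an interval of length $t$ has no stop with probability at most $\exp(-(1-\eps)t\,\tilde g(p|S|))$, provided $\eta'$ is small. Taking $s$ large gives the stated bound. Finally, if $p|S|\to0$ then with probability $1-o(1)$ the prism has no flaw, and it is then blocked.
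\end{pf}

\begin{pfof}{Proposition \ref{base}}
Project onto the first $h+1$ coordinates. For a box $R$ in the projected window, let $\ell x_i(R)$ be the number of sites along its $i$th side. Let $\|R\|$ be the sum of these numbers, and put $W(R)=W(x(R))$. Let $\mathcal S(R)$ be the increasing event that some $\HH$-group has projected bounding box $R$. Put $T=\ell^{1/4}$. We prove by induction on $\|R\|\ge T$ that
\begin{equation}\label{ind}
\prob(\mathcal S(R)\mid Q)\le\exp\big(-(1-5\eps)\ell W(R)-\sqrt T\big).
\end{equation}
Summing over the polynomially many boxes with $\|R\|\ge b\ell$ and using Lemma \ref{var} (iii) then proves the proposition, since $\eps$ is arbitrary.

If $\|R\|\le5T$, then order $T$ disjoint prisms along the longest side of $R$ are unblocked. Each is so with probability $o(1)$, and $\ell W(R)\le5T\tilde g(0)$. This gives (\ref{ind}).

Next let $R_0\subseteq R$ with $\|R\|-\|R_0\|\le3T$. In each direction $i\le h+1$, pack disjoint slabs into the range of $R$ outside the range of $R_0$. Give each slab the prism over the corresponding face of $R_0$. These prisms are disjoint. They are also disjoint from the region $\mathcal C$ of sites over $R$ having at least two projected coordinates outside the ranges of $R_0$.

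Let $\mathcal D(R_0,R)$ be the event that, for each of these slabs, either its prism is unblocked or its intersection with $\mathcal C$ contains a flaw. By Lemma \ref{block} (i), $\mathcal S(R)$ implies $\mathcal D(R_0,R)$. Moreover $\mathcal D(R_0,R)$ is independent of the seeds over $R_0$.

The expected number of flaws in $\mathcal C$ is $O(T^2/\ell)+o(1)=o(1)$. So the size $n$ of a largest disjoint family of them satisfies $\prob(n\ge m)\le o(1)^m$. At most $O(n)$ slabs contain a flaw of $\mathcal C$. Conditioning on the seeds in $\mathcal C$ and using Lemma \ref{block} (ii), we get
\begin{equation}\label{grow2}
\prob(\mathcal D(R_0,R)\mid Q)\le O(1)\exp\Big(-(1-4\eps)\ell\sum_i\big(x_i(R)-x_i(R_0)\big)\tilde g\big(\hat x_i(R_0)\big)\Big).
\end{equation}

Now let $\|R\|>5T$, and take a minimal group with box $R$. Pass repeatedly to the child whose box has the larger value of $\|\cdot\|$. Stop on reaching a box $R_0$ for which one of the following holds.
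\begin{enumerate}
\item[(a)] $\|R\|-\|R_0\|\ge T$. Then $\|R\|-\|R_0\|\le3T$, and $\mathcal S(R_0)\cap\mathcal D(R_0,R)$ occurs.
\item[(b)] Case (a) does not hold, but the boxes $R_1,R_2$ of both children have $\|R_i\|\ge T$. Then $\mathcal S(R_1)$ and $\mathcal S(R_2)$ occur disjointly, and $\mathcal D(R_0,R)$ occurs. By minimality, $R_1,R_2\ne R$.
\end{enumerate}
In case (a), we combine (\ref{grow2}), the inductive hypothesis and Lemma \ref{var} (i). This gives the right side of (\ref{ind}) times $e^{-\Omega(T)}$.

In case (b), each side of $R_0$ is at most $\kappa$ more than the sum of the corresponding sides of $R_1$ and $R_2$. So Lemma \ref{var} gives $\ell W(R_0)\le\ell W(R_1)+\ell W(R_2)+O(1)$. With the BK inequality and (\ref{grow2}), this gives the right side of (\ref{ind}) times $O(e^{-\sqrt T})$.

There are only polynomially many choices of boxes, so (\ref{ind}) follows.
\end{pfof}

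\paragraph{Higher levels.}
The next proposition raises the level by one, and thereby adds one exponential.

\begin{prop}\label{reduce}
Let $h+1\le j<d$ and $\delta\in(0,1)$. There is a constant $C$ such that the following holds for all large $D$ and all $t\ge D^C$. If
$$w_j(D)\le t^{-j-\delta}\qquad\text{and}\qquad w_{j+1}(D)\le t^{-2d},$$
then $w_{j+1}(t)\le\exp(-t/D^C)$.
\end{prop}

\begin{pf}
It suffices to treat $\HH=\HH_{j+1}$, since the hypotheses for $j$ imply those for all larger values. Discard the seeds outside a window $\Omega$ of radius $3t$.

{\em Rare events.} Call $x\in\Omega$ {\em bad} if it lies in an $\HH'$-group with diameter in $[D,3D]$, for some half-space $\HH'$ of level at least $j$. Call it {\em very bad} if the level can be taken at least $j+1$. Half-spaces have $O(D^d)$ different traces on $B(x,4D)$. So these events have probabilities $O(D^dt^{-j-\delta})$ and $O(D^dt^{-2d})$.

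Let $n_0=\lceil2(d+2)/\delta\rceil$. A {\em defect} is either
\begin{itemize}
\item one very bad site, or
\item a set of $n_0$ bad sites, at mutual distance more than $8D$, all within distance $30Dn_0$ of one $j$-dimensional axis-parallel plane.
\end{itemize}
Sites more than $8D$ apart are bad independently. So for $C$ large, the expected number of defects is at most $t^{-1}+O(t^d)(t^{-\delta/2})^{n_0}\le2/t$.

Take a maximal family of defects whose sites are at mutual distance more than $8D$, and call these sites {\em marked}. Every defect has a site within $8D$ of a marked site. The family has size at least $m$ with probability at most $(2/t)^m$. It therefore suffices to prove the following deterministic statement: if the family has size $n$, then every $\HH$-group has diameter at most $D^{O(1)}(n+1)$.

{\em Covering.} For $1\le i\le d$ and either sign, consider the linear form
$$\phi(x)=\pm x_i+\sum_{k>\max(i,j+1)}D^{2k}x_k.$$
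Let $\Phi$ be the maximum of these $2d$ forms. The system is triangular, so $|x|\le D^{O(1)}\Phi(x)$. Each form has Lipschitz constant at most $2D^{2d}$. Put $\rho_0=D^{2d+2}$. A change of order $\rho_0$ in a form thus requires a displacement of order at least $D^2$.

Surround each marked site $z$ by the polytope $\{x:\Phi(x-z)\le\rho_0\}$. Whenever two polytopes with parameters $(z_1,\rho_1)$ and $(z_2,\rho_2)$ share a point $w$, replace them by the one with parameters $(z_1+z_2-w,\rho_1+\rho_2)$. We end with disjoint polytopes whose parameters $\rho$ sum to at most $\rho_0n_0n$. Each marked site $x$ satisfies $\Phi(x-z)\le\rho-\rho_0$ for its own polytope. The {\em middle} of a polytope is the set $\{\Phi(x-z)\le\rho-\rho_0/2\}$.

We claim that every $\HH$-group $A'$ either has diameter less than $D$, or has $X_\HH(A')$ contained in the middle of one polytope. This implies the deterministic statement.

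We use induction on merging. Let $A'$ have diameter at least $D$. If both children have diameter less than $D$, then $A'$ consists of very bad sites. So it is close to a marked site, and the claim holds. Otherwise $A'$ lies within $D+\kappa$ of the middle of one polytope, since different middles are far apart. Translate the forms by $z$. By (G2), $A'$ contains a very bad site, and therefore a site at which $\Phi\le\rho-0.99\rho_0$. Fix one form $\phi$. We must show that $\phi\le\rho-\rho_0/2$ on $X_\HH(A')$.

{\em The barrier.} The zone
$$\mathcal Z=\{x:\ \Phi(x)\le\rho-\rho_0/4,\ \ \phi(x)>\rho-0.9\rho_0\}$$
is farther than $8D$ from all marked sites, so it contains no defect. Write $\phi(x)=\pm x_i+\psi(y)$, where $y$ is the vector of coordinates of $x$ with index greater than $\max(i,j+1)$ and $\psi$ is affine. For each $y$ we choose an integer $J(y)$ with
$$0\le J(y)+\psi(y)-(\rho-0.75\rho_0)\le21Dn_0,$$
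and we set $Y=\HH\cup\{x:\pm x_i<J(y)\}$. The choice is made as follows.

If $i\le j+1$, the {\em step} $\{\pm x_i=J(y)\}$ at a given $y$ is a $j$-dimensional plane. We choose it at distance more than $4D$ from all bad sites of $\mathcal Z$. Among $n_0$ candidates at spacing $20D$, one must work, since $\mathcal Z$ contains no defect. If $i\ge j+2$, we require only that $|J(0)|>10D$.

Order the vectors $y$ by their last differing coordinate. If $y'<y$ and $|y-y'|\le8D$, then $\psi(y)-\psi(y')\ge D^2/2$, and so $J(y')-J(y)>100D$. Now consider a ball of radius $4D$, and its sections of constant $y$ taken in this order. The set $Y$ contains an initial run of these sections, then part of at most one section, and nothing of the rest. For $i\ge j+2$, the condition on $J(0)$ ensures that $\HH$ and $\{\pm x_i<J(0)\}$ do not both cut the section $y=0$ properly.

It follows that on each such ball, $Y$ coincides with a half-space. Either this has level at least $j+1$, or else $i\le j+1$ and it has level $j$, with one of the steps as its edge and that step meeting the ball. In particular, $Y$ is a background without corners.

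Let $A''=A'\cap\mathcal Z$. The other seeds of $A'$ have $\phi\le\rho-0.9\rho_0$, so they lie deep inside $Y$. Suppose that $X_\HH(A')$ has a site with $\phi>\rho-\rho_0/2$. By (G1), it contains a path with steps at most $\kappa$, of diameter more than $D$, on which $\phi>\rho-0.7\rho_0$. By (G3) this path lies in $X_Y(A'')$. By (G1) and (G2), $A''$ contains a $Y$-group with diameter in $[D,3D]$.

Take any seed of this group and consider the ball of radius $4D$ around it. The seed is either very bad, or bad and within $4D$ of a step. It lies in $\mathcal Z$, so both alternatives are impossible. This proves the claim.
\end{pf}\begin{pfof}{Theorem \ref{main} (ii)}
Choose $\lambda'>0$ and $\eps>0$ with
$$\limsup p^{1/h}\log_{(r-1)}L<\lambda'<(1-\eps)(\lambda-2\eps).$$
Since $I$ is increasing in $p$, we may assume that $p^{1/h}\log_{(r-1)}L=\lambda'$. With $b$ as in Proposition \ref{base}, put
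$$t_{h+1}=b\ell,\qquad t_{h+2}=e^{(\lambda-2\eps)\ell},\qquad t_{j+1}=\exp(t_j^{1-\eps})\quad(j\ge h+2).$$
We claim that for some $\delta>0$, all small $p$ and all $h+1\le j\le d$,
$$w_j(t_j)\le t_{j+1}^{-j-\delta},\qquad\text{and, if }j<d,\qquad w_{j+1}(t_j)\le t_{j+1}^{-2d}.$$
For $j=h+1$ this is Proposition \ref{base}. Given the claim for some $j<d$, Proposition \ref{reduce} yields
$$w_{j+1}(t_{j+1})\le\exp(-t_{j+1}/t_j^C)\le t_{j+2}^{-2d}.$$
This implies both bounds for $j+1$.

Since $d+1=h+r$, we have $\log_{(r-1)}t_{d+1}\ge(1-\eps)(\lambda-2\eps)\ell-O(1)$. Hence $t_d+1<L\le t_{d+1}$ for small $p$. By (G1) and (G2) with $Y=\emptyset$, an active path between opposite faces yields a group with diameter in $[t_d,3t_d]$. Therefore
$$I(L,p,q)\le L^dw_d(t_d)\le t_{d+1}^{-\delta}\to0.$$
\end{pfof}

\end{document}
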